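\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\ord}{ord}

\title{Elliptic factors of Jacobians and their moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study curves mapping onto $n$ elliptic curves with algebraically independent $j$-invariants. In the first part we show that, for $n\ge 2$, at most $6(g-1)/(n-1)$ points of such a curve of genus $g$ are sent to torsion points of the product. This bound is attained for every $n$.

In the second part we deduce that the genus grows at least quadratically with $n$. In particular a family of curves of genus $g$ with completely decomposable Jacobians has at most $1+21\sqrt{g-1}$ moduli.
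\end{abstract}

\maketitle

\pagestyle{plain}
\section{Introduction}

A Jacobian is called completely decomposable when it is isogenous to a product of elliptic curves. Ekedahl and Serre asked in \cite{ES} in which genera such Jacobians exist, and Moonen and Oort raised the same question for families of positive dimension (see \cite[Section 6]{MO}). Many families have been found by means of group actions (see \cite{PR}), and they have very few moduli. On the other hand the upper bounds for the number of moduli that we have found in the literature are linear in the genus, like the obvious bound $g$.

Behind this there is a more basic problem: how small can the genus of an irreducible curve be, if it dominates each of $n$ very general elliptic curves? For curves on a very general abelian variety of dimension $n$, Pirola obtained in \cite{Pi} a lower bound for the genus which is quadratic in $n$. A product of elliptic curves is harder to handle. It has $n$ moduli instead of $n(n+1)/2$, and it is generated by a connected curve whose components have total genus $n$, the union of the axes. The closest result we know is due to Im, Larsen and Zhan, who study rational curves on the Kummer variety of the product (see \cite{ILZ}). It implies that for large $n$ the dominating curve is not hyperelliptic.

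The purpose of this paper is to prove a quadratic lower bound for the genus. It will come from a count of torsion points. We say that elliptic curves $E_1,\dots ,E_n$ are \emph{independent} if their $j$-invariants are algebraically independent over $\mathbb Q$; this holds for a very general $n$-tuple. Given non-constant maps $f_i:C\to E_i$ we write $f=(f_1,\dots ,f_n)$, and we denote by $m_p(f)\ge 1$ the minimum of the ramification indices of the $f_i$ at $p\in C$. Our first result is:

\vskip 3mm
\begin{thm}\label{torsion}
Let $E_1,\dots ,E_n$ be independent elliptic curves, $n\ge 2$, and let $C$ be a curve of genus $g$ with non-constant maps $f_i:C\lra E_i$. Then
\[
 \sum_{f(p)\ \mathrm{torsion}} m_p(f)\ \le \ \frac{6(g-1)}{n-1}.
\]
\end{thm}

Equality occurs for every $n\ge 2$, see Remark \ref{example}. The degrees of the maps play no role, and the bound improves as $n$ grows. For comparison, the general bound of \cite{LSW} for the torsion points of a non-isotrivial curve in its Jacobian is quadratic in $g$.

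The proof is by deformation and combines two known tools. The first one is the adjoint form, introduced by Collino and Pirola in \cite{CP} and generalized in \cite{PZ}. It was used in \cite{NP} to bound the number of moduli of abelian varieties dominated by hyperelliptic Jacobians. The second one is the Manin map \cite{Ma}, whose vanishing on torsion points is a classical way of counting them (see for instance \cite{Bu}). The new point is that a single adjoint form of maximal order controls, at the same time, the poles of the Manin maps of all the remaining factors.

\vskip 3mm
The curve $C$ need not pass through any torsion point. However the difference map contracts the diagonal of $C\times C$ to the origin, so Theorem \ref{torsion} gives information on the curves of that surface. In this way we get our main result:

\vskip 3mm
\begin{thm}\label{main}
Let $C$ be a curve of genus $g$ which dominates $n\ge 1$ independent elliptic curves. Then
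\[
 n\le 1+21\sqrt{g-1}, \qquad \text{that is} \qquad g\ge 1+\frac{(n-1)^2}{441}.
\]
\end{thm}

In other words, the $j$-invariants of all the elliptic factors of a Jacobian of dimension $g$ generate a field of transcendence degree at most $1+21\sqrt{g-1}$. Nothing is assumed on the other factors. For the families considered at the beginning this gives:

\vskip 3mm
\begin{thm}\label{decomposable}
Let $\mathcal Y\subset \mathcal M_g$, $g\ge 2$, be a closed irreducible subvariety whose very general element has completely decomposable Jacobian. Then $\dim \mathcal Y\le 1+21\sqrt{g-1}$.
\end{thm}

These two statements concern the order of growth: the constant has not been optimized, and the obvious bound is better for $g\le 441$. We do not claim that $\sqrt g$ is the true order. Fibre products reach only $n$ of the order of $\log g$ in Theorem \ref{main}, and we do not know whether the dimension in Theorem \ref{decomposable} is bounded by an absolute constant.

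\vskip 3mm
The paper is organized as follows. Section 2 contains the proof of Theorem \ref{torsion}. In section 3 we apply it to curves on $C\times C$ and we obtain Theorems \ref{main} and \ref{decomposable}.

\vskip 3mm
The ground field is $\mathbb C$. Curves are smooth, projective and irreducible, except for curves lying on a given variety, which may be singular. ``Very general'' means outside a countable union of proper closed subvarieties.

\vskip 5mm
\section{Torsion points on curves in products of elliptic curves}

In this section we prove Theorem \ref{torsion}. It is enough to fix distinct points $p_1,\dots ,p_s\in C$ with torsion images, to put $k_r=m_{p_r}(f)$, and to show that
\begin{equation}\label{goal}
 (n-1)(k_1+\dots +k_s)\le 3(2g-2).
\end{equation}
We start by putting these data in a family.

\begin{rem}\label{family}
Write $E_i$ in Legendre form $y^2=x(x-1)(x-\lambda_i)$. The $\lambda_i$ are algebraically independent. The curves, the maps and the points are defined over a finitely generated extension of $\overline{\mathbb Q}$, so they spread out over a smooth irreducible variety $Y$ on which $\lambda=(\lambda_1,\dots ,\lambda_n):Y\to \mathbb A^n$ is dominant. After shrinking $Y$ we have:
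\begin{itemize}
\item a smooth projective family $\mathcal C\to Y$ of curves of genus $g$;
\item maps $f_i:\mathcal C\to \mathcal E_i$ to the Legendre curves with parameter $\lambda_i$, non-constant on every fibre;
\item disjoint sections $P_1,\dots ,P_s$ of $\mathcal C$ such that $f_i(P_r)$ is a torsion section, and $f_i$ has ramification index at least $k_r$ at $P_r$ on every fibre.
\end{itemize}
These properties are preserved by restriction to subvarieties of $Y$. Cutting by general hyperplanes and shrinking again, we can assume that $\dim Y=n$ and that $\lambda$ is \'etale.
\end{rem}

Over a small polydisc $U\subset Y$ we write $\mathcal E_i=\mathbb C/(\mathbb Z+\tau_i\mathbb Z)$. Then $\tau_1,\dots ,\tau_n$ are coordinates on $U$. On the total space $\mathcal C_U$ the map $f_i$ is locally given by a holomorphic function $u_i$. We allow ourselves to modify these local functions by
\begin{equation}\label{change}
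 u_i\longmapsto u_i+\alpha+\beta\tau_i,\qquad \alpha,\beta\in \mathbb Q.
\end{equation}
In this way, if $z$ is a local equation of $P_r$, we can assume that all the $u_i$ are divisible by $z^{k_r}$ near $P_r$.

\vskip 3mm
Consider a partition $\{1,\dots ,n\}=I\sqcup J\sqcup L$ with $|J|=|I|+1$. We write $du_J=\bigwedge_{j\in J}du_j$, and similarly for the $\tau_i$. The form $du_J\wedge d\tau_J\wedge d\tau_L$ has degree $n+1$ and is not affected by (\ref{change}). Hence there is a holomorphic relative $1$-form $\omega_{I,J}$ on $\mathcal C_U\to U$ such that
\[
 du_J\wedge d\tau_J\wedge d\tau_L=\omega_{I,J}\wedge d\tau_1\wedge \dots \wedge d\tau_n.
\]
Up to sign, in a fibre coordinate $z$, it is the Jacobian determinant of the $u_j$, $j\in J$, with respect to $z$ and the $\tau_i$, $i\in I$, multiplied by $dz$. For $|I|=1$ it represents the adjoint form of \cite{CP}.

Since $f_1$ is not constant, $\omega_{\emptyset,\{1\}}\ne 0$. From now on we fix a partition such that
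\[
 \omega:=\omega_{I,J}\ \text{ is not identically zero and }\ \rho:=|I|\ \text{ is maximal.}
\]
Thus $|L|=n-1-2\rho$; the set $L$ may be empty.

Where $\omega$ does not vanish, the functions $u_j$ ($j\in J$) and $\tau_l$ ($l\in J\cup L$) are local coordinates on $\mathcal C_U$. For $i\in L$ let $\theta_i$ be the coordinate vector field corresponding to $\tau_i$. It is determined by
\[
 \theta_i(u_j)=0\quad (j\in J),\qquad \theta_i(\tau_l)=\delta_{il}\quad (l\in J\cup L).
\]
These conditions are invariant under (\ref{change}). By Cramer's rule the $\theta_i$ are meromorphic vector fields on $\mathcal C_U$, holomorphic where $\omega\neq 0$, and they commute. We define
\[
 w_i=\theta_i(u_i),\qquad M_i=\theta_i(w_i)\qquad (i\in L).
\]
The change (\ref{change}) adds the constant $\beta$ to $w_i$. Therefore $M_i$ is a well-defined meromorphic function on $\mathcal C_U$, holomorphic where $\omega\ne 0$.

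\vskip 3mm
\begin{lem}\label{separate}
If $i,l\in L$ are distinct, then $\theta_l(u_i)=\theta_l(w_i)=0$.
\end{lem}

\begin{proof}
Expanding $du_i$ in the coordinates above we find
\[
 \omega_{I\cup\{l\},\,J\cup\{i\}}=\pm\,\theta_l(u_i)\,\omega .
\]
The left hand side is zero by the maximality of $\rho$, so $\theta_l(u_i)=0$. Then $\theta_l(w_i)=\theta_i\theta_l(u_i)=0$.
\end{proof}

To see that the functions $M_i$ are not trivial we use the elliptic case of the theorem of the kernel.

\begin{thm}[Manin, \cite{Ma}]\label{kernel}
Let $\mathcal E\to B$ be a non-isotrivial family of elliptic curves over a smooth irreducible quasi-projective curve, and let $\sigma$ be an algebraic section. If on some disc the elliptic logarithm of $\sigma$ is a linear combination of the periods with constant complex coefficients, then $\sigma$ is a torsion section.
\end{thm}

\begin{lem}\label{nonzero}
For every $i\in L$ the function $M_i$ is not identically zero.
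\end{lem}

\begin{proof}
Assume that $M_i=0$, and take any point $q\in \mathcal C_U$ with $\omega(q)\ne 0$. Near $q$, the integral curve of $\theta_i$ through $q$ is obtained by fixing the $\lambda_l$, for $l\in (J\cup L)\setminus\{i\}$, and the points $f_j\in \mathcal E_j\subset \mathbb P^2$, for $j\in J$. These conditions are algebraic, so the integral curve is an open piece of an irreducible algebraic curve $B\subset \mathcal C$. The function $\lambda_i$ is not constant on $B$.

Along the integral curve $M_i=d^2u_i/d\tau_i^2$, hence $u_i=\alpha+\beta\tau_i$ there, with $\alpha,\beta\in\mathbb C$. We look at $f_i$ as a section of the pull-back of $\mathcal E_i$ to the normalization of $B$. By Theorem \ref{kernel} it is torsion, and in particular $f_i(q)$ is a torsion point. So $f_i$ takes countably many values on a non-empty open set of some fibre of $\mathcal C_U$. This is impossible, since $f_i$ is not constant on the fibres.
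\end{proof}

\vskip 3mm
Let $\mathcal D\subset \mathcal C_U$ be the reduced hypersurface formed by the sections $P_r$, the zeros of $\omega$, and the zeros and poles of the $M_i$. We fix a general point $y\in U$, so that $\mathcal D\to U$ is \'etale over a neighbourhood of $y$. Let $p\in C_y\cap \mathcal D$ and let $z$ be a local equation of $\mathcal D$ at $p$. Then $z,\tau_1,\dots ,\tau_n$ are coordinates at $p$.

Denote by $K$ the field of germs of meromorphic functions on $\mathcal C_U$ at $p$, by $\ord$ the order along $z=0$, and by $R\subset K$ the corresponding discrete valuation ring. By the choice of $y$, the numbers $\ord \omega$ and $\ord M_i$ are also the orders at $p$ of the restrictions of $\omega$ and $M_i$ to $C_y$.

We work in the $K$-vector space $V$ of germs of meromorphic $1$-forms modulo the $d\tau_j$, $j\in J$. It contains two free $R$-modules of maximal rank:
\[
 \Lambda_0=\big\langle dz,\ d\tau_l\ (l\in I\cup L)\big\rangle_R\ \subset\
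 \Lambda_1=\Big\langle \frac{dz}{z},\ d\tau_l\ (l\in I\cup L)\Big\rangle_R .
\]
Notice that $dw/w\in \Lambda_1$ for every $w\in K^*$. Let $W\subset V$ be the subspace spanned by the $du_j$, $j\in J$, which has dimension $\rho+1$. By Lemma \ref{separate}, for $i\in L$ we have
\begin{equation}\label{congruences}
 du_i\equiv w_i\,d\tau_i,\qquad dw_i\equiv M_i\,d\tau_i \pmod W.
\end{equation}
The next lemma is the key step. It bounds a sum of orders of poles, one for each index in $L$, by a single order of vanishing.

\vskip 3mm
\begin{lem}\label{poles}
Let $e\in\{0,1\}$ and $k\ge 0$ be such that $z^{-k}du_j\in \Lambda_e$ for all $j\in J$. Suppose that for each $i\in L$ we are given $\gamma_i\in \Lambda_e$ and $c_i\in K^*$ with $\gamma_i\equiv c_i\,d\tau_i \pmod W$. Then
\[
 \sum_{i\in L}\max(0,-\ord c_i)\ \le\ \ord\omega+e-(\rho+1)k.
\]
\end{lem}

\begin{proof}
By the definition of $\omega$, the right hand side is the order of
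\[
 \eta=\Big(\bigwedge_{j\in J}z^{-k}du_j\Big)\wedge d\tau_L
\]
with respect to a generator of $\det\Lambda_e$. Let $L'$ be the set of the $i\in L$ with $\ord c_i<0$. For $i\in L'$ the form
\[
 \beta_i=d\tau_i-c_i^{-1}\gamma_i
\]
belongs to $W\cap\Lambda_e$ and is congruent to $d\tau_i$ modulo $z\Lambda_e$. So the $\beta_i$ are linearly independent modulo $z$, and they can be completed to a basis of the free $R$-module $W\cap \Lambda_e$, of rank $\rho+1$. Let $\beta$ be the exterior product of this basis.

The forms $z^{-k}du_j$ lie in $W\cap\Lambda_e$, hence $\eta\in R\cdot \beta\wedge d\tau_L$. In the product $\beta\wedge d\tau_L$ each $\beta_i$ can be replaced by $-c_i^{-1}\gamma_i$. It follows that $\eta\in \big(\prod_{i\in L'}c_i^{-1}\big)\det\Lambda_e$, which is the assertion.
\end{proof}

\vskip 3mm
\begin{proof}[Proof of Theorem \ref{torsion}]
Put $M=\prod_{i\in L}M_i$, with $M=1$ if $L$ is empty. By Lemma \ref{nonzero} and the choice of $y$, it restricts to a non-zero meromorphic function on $C_y$. The same lemma shows that no local choice of $u_i$ or $w_i$, $i\in L$, is identically zero. We estimate the order of $M$ at a point $p\in C_y$ in terms of $a=\ord_p\omega$.

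\vskip 3mm
\textbf{Case 1:} The point $p$ does not lie on any $P_r$. We claim that
\begin{equation}\label{unmarked}
 \ord_p M\ge -3a.
\end{equation}
If $a=0$ then $M$ is holomorphic at $p$. If $a\ge 1$ we apply Lemma \ref{poles} twice with $k=0$, using (\ref{congruences}). With $e=0$, $\gamma_i=du_i$ and $c_i=w_i$ we get
\[
 \sum_{i\in L}\ord w_i\ge -a.
\]
With $e=1$, $\gamma_i=dw_i/w_i$ and $c_i=M_i/w_i$ we get
\[
 \sum_{i\in L}\ord (M_i/w_i)\ge -a-1.
\]
Adding them up, $\ord_pM\ge -2a-1\ge -3a$.

\vskip 3mm
\textbf{Case 2:} The point $p$ lies on $P_r$. Setting $k=k_r$, we claim that
\begin{equation}\label{marked}
 \ord_p M\ge (n-1)k-3a.
\end{equation}
Choose all the $u_i$ divisible by $z^k$. Then $z^{-k}du_j\in\Lambda_1$ for $j\in J$. Put
\[
 b=a+1-(\rho+1)k .
\]
We apply Lemma \ref{poles} with $e=1$, first to $\gamma_i=du_i/u_i$, $c_i=w_i/u_i$, and then to $\gamma_i=dw_i/w_i$, $c_i=M_i/w_i$. It gives $b\ge 0$ and
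\[
 \sum_{i\in L}\ord(w_i/u_i)\ge -b,\qquad \sum_{i\in L}\ord(M_i/w_i)\ge -b.
\]
Moreover $\ord u_i\ge k$, and $b\le a-\rho k$ because $k\ge 1$. Therefore
\[
 \ord_pM\ \ge\ |L|k-2b\ \ge\ |L|k-3b\ \ge\ (|L|+3\rho)k-3a .
\]
Since $|L|+3\rho=n-1+\rho$, this proves (\ref{marked}).

\vskip 3mm
Now we add (\ref{unmarked}) and (\ref{marked}) over all the points of $C_y$. The divisor of $M$ has degree $0$ and the divisor of $\omega$ has degree $2g-2$. Hence
\[
 0\ge (n-1)(k_1+\dots +k_s)-3(2g-2),
\]
which is (\ref{goal}).
\end{proof}

\vskip 3mm
\begin{rem}\label{example}
Let $C$ be the normalization of the fibre product over $\mathbb P^1$ of the $n$ curves $y_i^2=x(x-1)(x-\lambda_i)$. It is a connected $(\mathbb Z/2)^n$-covering with $n+3$ branch points, each of index $2$. So $2g-2=2^{n-1}(n-1)$. There are $3\cdot 2^{n-1}$ points of $C$ over $0,1,\infty$, and all of them are sent to $2$-torsion points. Since $3\cdot 2^{n-1}=6(g-1)/(n-1)$, Theorem \ref{torsion} is sharp for all $n\ge 2$.
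\end{rem}

\vskip 5mm
\section{Elliptic factors of Jacobians and applications}

We now prove Theorem \ref{main}, and then we deduce Theorem \ref{decomposable}. The idea is to find a curve on $C\times C$ whose intersection with the diagonal is large compared with its genus. We will need the following consequence of Reider's theorem.

\begin{thm}[Reider, \cite{Re}]\label{reider}
Let $H$ be a divisor on a smooth projective surface $X$. If $H^2\ge 10$ and $H\cdot \Gamma\ge 3$ for every irreducible curve $\Gamma\subset X$, then $K_X+H$ is very ample.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
We argue by induction on $g$, for all $n$ at once. Independent elliptic curves are not isogenous, so $g=1$ forces $n=1$. Hence we can assume that $n\ge 2$ and $h:=g-1\ge 1$. We have to show that $n-1\le 21\sqrt h$.

Let $X=C\times C$, let $\Delta$ be the diagonal, and let $F$ be the sum of a fibre of each projection. The divisor $F$ is ample and
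\[
 F^2=F\cdot\Delta=2,\qquad \Delta^2=-2h,\qquad K_X\equiv 2hF.
\]
We use the real class
\[
 D=tF-\Delta,\qquad t=\sqrt g+1,
\]
which is familiar from the study of the nef cone of $X$ (see \cite[Section 1.5.B]{La}). It satisfies
\[
 D^2=0,\qquad D\cdot F=2\sqrt g,\qquad D\cdot\Delta=2\sqrt g\,(\sqrt g+1).
\]

Consider the maps
\[
 \delta_i:X\lra E_i,\qquad \delta_i(x,x')=f_i(x)-f_i(x'),
\]
which send $\Delta$ to the origin. Let $\Gamma\ne\Delta$ be an irreducible curve on $X$, with normalization $\nu:\tilde\Gamma\to X$, and let $m$ be the number of indices $i$ such that $\delta_i$ is not constant on $\Gamma$. For these indices $(\delta_i\circ\nu)^*(0)\ge \nu^*\Delta$. So, if $m\ge 2$, Theorem \ref{torsion} applied to $\tilde \Gamma$ gives
\begin{equation}\label{basic}
 (m-1)\,\Gamma\cdot\Delta\ \le\ 3\big(2g(\tilde\Gamma)-2\big)\ \le\ 3\,\Gamma\cdot(\Gamma+K_X).
\end{equation}
The choice of $\Gamma$ depends on whether $D$ is nef.

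\vskip 3mm
\textbf{Case 1:} The class $D$ is nef.

For a positive integer $N$ consider the divisor
\[
 H=\lceil Nt+3\rceil F-N\Delta= ND+bF,\qquad 3\le b<4.
\]
We have $H^2\ge 18$, and $H$ has degree at least $3$ on every curve. By Theorem \ref{reider} there is a smooth irreducible curve $\Gamma\neq \Delta$ in $|K_X+H|$. Being ample, it is not contained in a fibre of any $\delta_i$, so $m=n$. From $\Gamma\equiv ND+(2h+b)F$ we get
\begin{align*}
 \Gamma\cdot(\Gamma+K_X)&=2N\sqrt g\,(6h+2b)+O(1),\\
 \Gamma\cdot\Delta&=2N\sqrt g\,(\sqrt g+1)+O(1),
\end{align*}
where the error terms are bounded independently of $N$. Letting $N$ go to infinity in (\ref{basic}) we obtain
\[
 n-1\ \le\ \frac{18h+24}{\sqrt g+1}\ \le\ \frac{21h+21\sqrt h}{\sqrt h+1}\ =\ 21\sqrt h .
\]

\vskip 3mm
\textbf{Case 2:} There is an irreducible curve $\Gamma$ with $D\cdot\Gamma<0$.

Since $D\cdot\Delta>0$, this curve is not the diagonal. We have $\Gamma\cdot\Delta>t\,F\cdot\Gamma>0$. As $D^2=0$ and $D\cdot F>0$, the Hodge index theorem implies that $\Gamma^2<0$. Therefore
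\[
 \Gamma\cdot(\Gamma+K_X)\ <\ 2h\,F\cdot\Gamma\ <\ \frac{2h}{t}\,\Gamma\cdot\Delta\ =\ 2(\sqrt g-1)\,\Gamma\cdot\Delta .
\]
If $m\ge 2$, then (\ref{basic}) gives $m\le 6\sqrt g-5$. Since $\sqrt g-\sqrt h\le 1/2$, we get
\[
 m\le 6\sqrt h,
\]
and this also holds when $m\le 1$.

Let $S$ be the set of the remaining $n-m$ indices. If $S$ is empty we are done. For $i\in S$ the map $\delta_i$ is constant on $\Gamma$, and the constant is zero because $\Gamma$ meets $\Delta$. Thus the map
\[
 (f_i)_{i\in S}:C\lra \prod_{i\in S}E_i
\]
identifies infinitely many pairs of distinct points, so it is not birational onto its image. Let $C'$ be the normalization of the image and $g'\ge 1$ its genus. The map $C\to C'$ has degree at least $2$, and the Riemann--Hurwitz formula gives $g'-1\le h/2$.

The curve $C'$ dominates $n-m$ independent elliptic curves. By the induction hypothesis $n-m-1\le 21\sqrt{h/2}$. Hence
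\[
 n-1\ \le\ \Big(\frac{21}{\sqrt2}+6\Big)\sqrt h\ <\ 21\sqrt h ,
\]
and the induction is complete.
\end{proof}

\vskip 3mm
\begin{proof}[Proof of Theorem \ref{decomposable}]
Let $k\subset\mathbb C$ be a countable algebraically closed field over which $\mathcal Y$ is defined. A very general point $[C]\in\mathcal Y$ lies on no proper subvariety of $\mathcal Y$ defined over $k$. So its coordinates generate an extension of $k$ of transcendence degree $\dim\mathcal Y$.

By hypothesis $JC$ is isogenous to a product $E_1\times\dots\times E_g$. Let $k'\subset \mathbb C$ be the algebraic closure of $\mathbb Q(j(E_1),\dots ,j(E_g))$. The finite subgroups of the product, and the polarizations on its quotients, are defined over $k'$. Hence the principally polarized Jacobian of $C$ is defined over $k'$, and by the Torelli theorem $[C]$ is a $k'$-point of $\mathcal M_g$. It follows that $k'$ has transcendence degree $n\ge \dim\mathcal Y$ over $\mathbb Q$.

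If $n=0$ there is nothing to prove. Otherwise $n$ of the curves $E_i$ are independent. Since $C$ generates $JC$, it dominates each of them, and Theorem \ref{main} gives $\dim\mathcal Y\le n\le 1+21\sqrt{g-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bu} A. Buium, \emph{Effective bound for the geometric Lang conjecture}, Duke Math. J. \textbf{71} (1993), 475--499.

\bibitem{CP} A. Collino, G.P. Pirola, \emph{The Griffiths infinitesimal invariant for a curve in its Jacobian}, Duke Math. J. \textbf{78} (1995), 59--88.

\bibitem{ES} T. Ekedahl, J.-P. Serre, \emph{Exemples de courbes alg\'ebriques \`a jacobienne compl\`etement d\'ecomposable}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{317} (1993), 509--513.

\bibitem{ILZ} B.-H. Im, M. Larsen, S. Zhan, \emph{Shimura varieties, Kummer varieties, and rational curves}, arXiv:2009.01128.

\bibitem{La} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

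\bibitem{LSW} N. Looper, J. Silverman, R. Wilms, \emph{A uniform quantitative Manin--Mumford theorem for curves over function fields}, arXiv:2101.04593.

\bibitem{Ma} Yu.I. Manin, \emph{Rational points of algebraic curves over function fields}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{27} (1963), 1395--1440.

\bibitem{MO} B. Moonen, F. Oort, \emph{The Torelli locus and special subvarieties}, Handbook of Moduli, Vol. II, International Press, 2013, 549--594.

\bibitem{NP} J.C. Naranjo, G.P. Pirola, \emph{Hyperelliptic Jacobians and isogenies}, Adv. Math. \textbf{335} (2018), 896--909.

\bibitem{PR} J. Paulhus, A.M. Rojas, \emph{Completely decomposable Jacobian varieties in new genera}, Exp. Math. \textbf{26} (2017), 430--445.

\bibitem{Pi} G.P. Pirola, \emph{Abel--Jacobi invariant and curves on generic abelian varieties}, Abelian Varieties (Egloffstein, 1993), de Gruyter, 1995, 237--250.

\bibitem{PZ} G.P. Pirola, F. Zucconi, \emph{Variations of the Albanese morphisms}, J. Algebraic Geom. \textbf{12} (2003), 535--572.

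\bibitem{Re} I. Reider, \emph{Vector bundles of rank $2$ and linear systems on algebraic surfaces}, Ann. of Math. \textbf{127} (1988), 309--316.

\end{thebibliography}

\end{document}
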